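\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{graphtheorem}{Theorem \ref{graphs}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\trv}{\pitchfork}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hull}{hull}

\begin{document}

\title{Virtual specialness without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a cubulated group is virtually special if and only if the intersections of its hyperplane stabilizers satisfy the descending chain condition. This extends Agol's theorem on cubulated hyperbolic groups, which is used in the proof. It follows that separability of the hyperplane stabilizers implies virtual specialness, and that the two finite stature conjectures of Huang and Wise hold.
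\end{abstract}

\maketitle

\section{Introduction}
Agol proved that a proper cocompact action of a hyperbolic group on a CAT(0) cube complex is virtually special \cite[Theorem 1.1]{Agol}. We replace hyperbolicity by a condition which is necessary as well as sufficient.

\begin{theorem}\label{main}
Let $G$ be any group acting properly and cocompactly on a CAT(0) cube complex $X$. The following are equivalent.
\begin{enumerate}
\item A finite index subgroup of $G$ acts freely on $X$ with special quotient.
\item Every hyperplane stabilizer is separable in $G$.
\item $G$ has finite stature with respect to the hyperplane stabilizers.
\item There is no infinite strictly descending chain of intersections of hyperplane stabilizers.
\end{enumerate}
\end{theorem}

{\bf Remark:} Hyperbolic groups satisfy (4) for an elementary reason, given in Section \ref{chain}. The simple lattices of Burger and Mozes \cite{BM} fail all four conditions.

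\begin{cor}\label{clean}
A compact non-positively curved cube complex in which no hyperplane crosses itself or self-osculates (directly or indirectly) is virtually special.
\end{cor}

\begin{graphtheorem}
A compact graph of non-positively curved cube complexes with virtually special vertex spaces is virtually special if and only if its fundamental group has finite stature with respect to the vertex groups. This holds in particular if the edge groups form a malnormal collection.
\end{graphtheorem}

The equivalence of (1) and (3), and Theorem \ref{graphs}, were conjectured by Huang and Wise \cite[Section 1]{HuW}. The implication from (2) to (1) answers a question which goes back to Haglund and Wise and is also recorded in \cite{HuW}. The criterion \cite[Theorem 9.19]{HW08} requires in addition that double cosets be separable.

Several extensions of Agol's theorem are known. Oreg\'on-Reyes \cite{OR} and Groves and Manning \cite{GM22} treated groups hyperbolic relative to compatibly virtually special subgroups. Huang and Wise proved Theorem \ref{graphs} for hyperbolic vertex groups \cite[Theorem 1.4]{HuW}, extending the combination theorem of \cite{HW12}. Shepherd \cite{Shep} removed hyperbolicity from several steps of \cite{HW12}, though not from the combination theorem itself. Recently Li established finite stature for cyclonormal edges \cite{Li1}, and virtual specialness for locally constant vertex spaces \cite{Li2}. Groves and Manning \cite{GM23} kept hyperbolicity and relaxed properness, a direction which we do not pursue.

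The proof of Theorem \ref{main} is an induction on the number of maximal product regions of $X$, which is finite by Section \ref{chain}. If there are none, then Agol's theorem applies. Otherwise we find in Section \ref{regions} a minimal factor $A$ of a product region. It is hyperbolic, so Agol's theorem applies to $A$. In Sections \ref{pingpong} and \ref{filling} we kill a deep finite index subgroup of the group acting on $A$. In Section \ref{cubulate} we cubulate the quotient, using walls which are unions of hyperplanes of $X$. Properness of the new action rests on Theorem \ref{parity}, which is proved in the appendix. In Section \ref{induction} we show that the quotient satisfies (4) and has fewer product regions, and we pull back a special cover.

Several of the tools are adapted from earlier work. The use of orthogonal complements and chain conditions in Lemma \ref{perps} follows Hagen and Susse \cite{HS}. Section \ref{pingpong} is modeled on the combination theorems of \cite{Gitik, MP}. Windmills are due to Dahmani, Guirardel and Osin \cite{DGO}, were extended to commuting rotation groups by Dahmani \cite{Dah}, and were used to lift polygons in \cite{DHS}. Induction by Dehn filling appears in \cite{AGM, Wise}, and building walls in a quotient from mod $2$ covers is an idea of Wise \cite{Wise}.

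\section{Definitions}
Throughout, $G$ acts properly and cocompactly on a CAT(0) cube complex $X$. We identify $X$ with its vertex set, carrying the edge metric $d$. Convex sets are non-empty, and $[x,y]$ is the convex hull of $\{x,y\}$. For $S\subset X$, let $\cH(S)$ be the set of hyperplanes which \emph{cross} $S$, meaning that they separate two of its points. Thus $d(x,y)=|\cH(x,y)|$.

The \emph{carrier} $[H]$ of a hyperplane $H$ is the convex set of endpoints of its dual edges. The stabilizer $G_H$ acts cocompactly on it. Two distinct hyperplanes are \emph{in contact} if their carriers meet, and they \emph{osculate} if they are in contact and do not cross. For a set $\cU$ of hyperplanes, put
$$X(x,\cU)=\{y\in X \mid \cH(x,y)\subset\cU\}.$$
This set is convex, and a convex set $C$ containing $x$ equals $X(x,\cH(C))$.

We use the following standard facts; see \cite{BHS, Hagen, HS, Wise}.
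\begin{itemize}
\item[(F1)] The nearest point projection $p_C$ to a convex set $C$ is $1$-Lipschitz, and $\cH(x,p_Cx)$ consists of the hyperplanes separating $x$ from $C$. If $C'$ is convex, then $p_C(C')$ is convex, its hyperplanes are $\cH(C)\cap\cH(C')$, and $p_{C'}$ maps it isometrically onto $p_{C'}(C)$. It equals $C\cap C'$ if this is non-empty. Finitely many pairwise intersecting convex sets have a common point (the Helly property).
\item[(F2)] Among more than $m\dim X$ hyperplanes separating two vertices, some $m+1$ are pairwise disjoint. Hence the hull of the $R$-neighborhood of a convex set lies in its $R\dim X$-neighborhood.
\item[(F3)] If $E,E'\le G$ act cocompactly on convex sets $C,C'$, then $E\cap E'$ acts cocompactly on $p_C(C')$.
\item[(F4)] Let $C\ni x$ be convex, and let $\cU$ consist of the hyperplanes crossing every member of $\cH(C)$. The \emph{orthogonal complement} $C^\perp_x=X(x,\cU)$ has $\cH(C_x^\perp)=\cU$. The hull of $C\cup C_x^\perp$ is a product $C\times C^\perp_x$, and its slices $C\times\{y\}$ are exactly the convex sets with the same hyperplanes as $C$.
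\item[(F5)] $X$ is hyperbolic if and only if $\min\{d(x,y),d(x,z)\}$ is bounded over all triples with $z\in[x,y]_x^\perp$.
\end{itemize}
We omit the basepoint from $C_x^\perp$ when it does not matter.

Write $S\preceq S'$ if $S$ lies in a bounded neighborhood of $S'$, and $S\sim S'$ if also $S'\preceq S$. For convex $C,C'$, the set $p_C(C')$ is a greatest lower bound of $C$ and $C'$. In particular $\cH(C)\subset\cH(C')$ implies $C\preceq C'$.

\begin{definition}
A convex set is \emph{cocompact} if its stabilizer acts cocompactly on it. A \emph{cocompact family} is an equivariant family of convex sets $S_t$, indexed by a $G$-set with finitely many orbits, such that the stabilizer $G_t$ of $t$ acts cocompactly on $S_t$. In such a family each vertex lies in $S_t$ for boundedly many $t$.
\end{definition}

\begin{definition}[\cite{HuW}]
$G$ has \emph{finite stature} with respect to a collection of subgroups if, for each member $E$, the infinite groups obtained by intersecting $E$ with arbitrarily many conjugates of members fall into finitely many $E$-conjugacy classes.
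\end{definition}

\begin{definition}
A subgroup $G_0\le G$ \emph{acts specially} if it acts freely on vertices, no element exchanges the sides of a hyperplane, hyperplanes in contact lie in different orbits, and whenever $H$ and $H'$ osculate no $G_0$-translate of $H'$ crosses $H$. The action of $G$ is \emph{virtually special} if some finite index subgroup acts specially.
\end{definition}
This is equivalent to condition (1) of Theorem \ref{main} by \cite[Proposition 3.10]{HW08}. We rely on two theorems about such actions.

\begin{theorem}[{\cite[Theorem 1.1]{Agol}}]\label{agol}
If $G$ is hyperbolic, then the action is virtually special.
\end{theorem}

\begin{theorem}[{\cite[Corollary 7.9]{HW08}, \cite[Theorem A.1]{OR}}]\label{sep}
If the action is virtually special and $E,E'\le G$ act cocompactly on convex sets, then $E$ and all double cosets $EgE'$ are closed in the profinite topology of $G$.
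\end{theorem}

\section{The chain condition}\label{chain}
For a convex set $C$, let $G^C$ be the subgroup preserving both halfspaces of every member of $\cH(C)$. It preserves $C\times C^\perp_x$ and acts trivially on the first coordinate, so it preserves $C^\perp_x$.

\begin{definition}
The action is \emph{Noetherian} if, for every increasing sequence of finite convex sets $C_n$, the sequence $G^{C_n}$ is eventually constant.
\end{definition}
If $X$ is hyperbolic and $C$ has large diameter, then $C^\perp$ is bounded by (F5), so $G^C$ is finite. Hence actions of hyperbolic groups are Noetherian. Proposition \ref{equiv} below shows that being Noetherian is equivalent to (4).

\begin{lemma}\label{perps}
Suppose that the action is Noetherian. Then $G^C$ acts cocompactly on $C_x^\perp$ for every convex $C\ni x$, and the collection $\fF_x$ of all the sets $C^\perp_x$ is finite.
\end{lemma}
\begin{proof}
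If $C$ is finite, the embeddings $C\to C\times\{y\}$, $y\in C_x^\perp$, fall into finitely many $G$-orbits, and an element carrying one to another lies in $G^C$. In general $G^C=G^{C'}$ for some finite convex $C'\subset C$ containing $x$, and $C^\perp_x$ is an invariant subset of $(C')_x^\perp$. This proves the first assertion.

The collection $\fF_x$ is closed under intersection, and $\perp$ is an order-reversing involution of it. Let $F_1\supset F_2\supset\cdots$ be members. The sets $C_n=(F_n)_x^\perp$ increase, so $G^{C_n}$ is eventually a fixed group acting cocompactly on $F_n$. Hence $F_n$ is eventually constant. By duality, ascending chains also terminate.

Suppose that $\fF_x$ is infinite. Since $\{x\}\in\fF_x$, we may choose $F\in\fF_x$ maximal among the members contained in infinitely many members. A member of $\fF_x$ belongs to $\fF_y$ for each of its points $y$, so $\Stab(F)$ permutes the members containing $F$. Each member properly containing $F$ contains a vertex $y\notin F$ adjacent to $F$, and up to $\Stab(F)$ there are finitely many such $y$. By maximality, the smallest member containing $F\cup\{y\}$ lies in only finitely many members. So the members containing $F$ lie in finitely many $G$-orbits. They are cocompact and contain $x$, so they are finite in number, a contradiction.
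\end{proof}
Thus $\fF=\bigcup_x\fF_x$ is a cocompact family.

\begin{lemma}\label{families}
Suppose that the action is Noetherian, and let $(S_t)$ be a cocompact family.
\begin{enumerate}
\item[(a)] For each $x$, the number of distinct sets $X(x,\cH(S_t))$ is bounded independently of $x$.
\item[(b)] If $Z_0$ is convex and $Z_n=p_{Z_{n-1}}(S_{t_n})$, then $Z_n\ne Z_{n-1}$ for only boundedly many $n$.
\item[(c)] If $Z$ is convex and cocompact, then some subgroup $E_Z$ acting cocompactly on $Z$ fixes every $t$ with $\cH(Z)\subset\cH(S_t)$.
\item[(d)] Every intersection of groups $G_t$ equals a finite subintersection, and $G$ has finite stature with respect to the $G_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $x'=p_{S_t}(x)$ and $F=[x,x']_x^\perp$. If $\cH(x,y)\subset\cH(S_t)$, then every member of $\cH(x,x')$ separates $\{x,y\}$ from $S_t$, so it crosses every member of $\cH(x,y)$. Hence $X(x,\cH(S_t))\subset F$. As $x'\in F_x^\perp$, Lemma \ref{perps} gives $h\in G^F$ with $d(x,hx')$ uniformly bounded. Since $h$ fixes the members of $\cH(F)$,
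$$X(x,\cH(S_t))=F\cap X(x,\cH(S_{ht})).$$
There are boundedly many possibilities for $F$ and for $ht$.

(b) This follows from (a), because for $x\in Z_n$ and $m\le n$ we have
\begin{equation}\label{iterated}
Z_m=Z_0\cap\bigcap_{1\le s\le m}X(x,\cH(S_{t_s})).
\end{equation}

(c) Let $x\in Z$ and $F=Z_x^\perp$. The group $G^F$ acts cocompactly on $F_x^\perp\supset Z$, so $E=G^F\cap\Stab(Z)$ acts cocompactly on $Z$. It preserves each slice $Z\times\{y\}$. If $\cH(Z)\subset\cH(S_t)$, then $S_t$ contains such a slice, so the $E$-orbit of $t$ has uniformly bounded size. Since $E$ is finitely generated, one finite index subgroup fixes all these $t$.

(d) Given $t_0,t_1,\dots$, put $Z_0=S_{t_0}$ and let $Z$ be the eventual value of $Z_n$. For large $n$ the group $G_{t_0}\cap\dots\cap G_{t_n}$ acts cocompactly on $Z$, by (F3). It is therefore one of the finitely many groups between $E_Z$ and $\Stab(Z)$. By (a) and \eqref{iterated}, there are finitely many possibilities for $Z$ up to $G_{t_0}$.
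\end{proof}

\begin{lemma}\label{cohopf}
Let $E\le G$ act cocompactly on a convex set $C$. If $gEg^{-1}\le E$, then $gEg^{-1}=E$.
\end{lemma}
\begin{proof}
We may take $C$ to be a minimal $E$-invariant convex set. Then $p_{gC}(C)=gC$, so $f=p_C\circ g$ is an isometric embedding of $C$ in itself. It carries a ball in $C$ of largest cardinality for its radius onto a ball. So $f(C)$ contains arbitrarily large balls of $C$. Since $gEg^{-1}$ preserves $C$ and acts cocompactly on $f(C)$, we get $f(C)=C$. Now $f$ conjugates the action of $E$ on $C$ to that of $gEg^{-1}$. The two groups have the same covolume, so they are equal.
\end{proof}

\begin{proposition}\label{equiv}
In Theorem \ref{main}, each of (3) and (4) is equivalent to the action being Noetherian. Moreover (1) implies (2), and (2) implies that the action is Noetherian.
\end{proposition}
\begin{proof}
A Noetherian action satisfies (3) by Lemma \ref{families}(d). If (4) fails, then some $G_H$ contains an infinite strictly descending chain of finite intersections of hyperplane stabilizers. By (F3) and Lemma \ref{cohopf}, these groups are pairwise non-conjugate, so (3) fails.

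Assume (4). An element fixing two disjoint hyperplanes preserves the sides of both. Hence $G^C$ has index at most $2^{\dim X}$ in $\bigcap_{H\in\cH(C)}G_H$, and the action is Noetherian.

Theorem \ref{sep} shows that (1) implies (2). Assume (2). There are finitely many orbits of pairs of hyperplanes in contact, so there is a finite index subgroup $G_0$ for which hyperplanes in contact lie in different orbits. Then distinct edges at a vertex are dual to hyperplanes in distinct $G_0$-orbits. Let $F=C^\perp_x$, and suppose that $g\in G_0$ and $y,gy\in F$. Induction along edge paths in $C$ shows that $g(u,y)=(u,gy)$ for all $u\in C$. Thus
$$G_0\cap G^C=\{g\in G_0\mid gF\cap F\neq\emptyset\}.$$
It follows that $F$ is the component of $x$ in the union of $\{x\}$ with the $G_0$-translates of the edges of $F$. There are finitely many $G_0$-orbits of edges, so for fixed $x$ there are finitely many possibilities for $F$, and hence for $G_0\cap G^C$. As $G_0$ has finite index, the action is Noetherian.
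\end{proof}

It remains to prove that Noetherian actions are virtually special. Corollary \ref{clean} will then follow from the last paragraph of the proof above. Until the end of Section \ref{induction}, the action is assumed to be Noetherian.

\section{Minimal product regions}\label{regions}
\begin{definition}
A \emph{product pair} is a pair $(Z,Z')$ of unbounded convex sets such that every member of $\cH(Z)$ crosses every member of $\cH(Z')$. We compare product pairs using $\preceq$ in each coordinate. Let $\kappa(G,X)$ be the number of $G$-orbits of $\sim$-classes of maximal product pairs.
\end{definition}
By Lemma \ref{families}(b), strict $\preceq$-chains in $\fF$ have bounded length. A product pair $(Z,Z')$ lies below $(F_x^\perp,F)$, where $F=Z_x^\perp\in\fF_x$. Hence every product pair lies below a maximal one, and $\kappa(G,X)$ is finite. If $\kappa(G,X)=0$, then one of $F,F_x^\perp$ is bounded for each $F\in\fF_x$, so $X$ is hyperbolic by (F5).

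Assume now that $\kappa(G,X)>0$. Among the maximal product pairs with entries in $\fF$, choose $(F,F')$ with $F'$ maximal for $\preceq$. Start from $F$, and successively project onto the current set the members $F_1\in\fF$ with $F\preceq F_1$. By Lemma \ref{families}(b) we reach a cocompact convex set $A\sim F$ with
\begin{equation}\label{canonical}
\cH(A)=\bigcap\{\cH(F_1)\mid F_1\in\fF,\ A\preceq F_1\}.
\end{equation}
Let $B=A^\perp$. Then $(A,B)\sim(F,F')$ is a maximal pair. The choice of $F'$, applied to a maximal pair above $(Z,Z^\perp)$, gives
\begin{equation}\label{minimal}
Z^\perp\sim B\quad\text{for every unbounded convex $Z$ with }\cH(Z)\subset\cH(A).
\end{equation}

Let $I=G/\Stab(\cH(A))$, with base point $o$. For $i\in I$, write $\cH_i$ and $P_i=A_i\times B_i$ for the corresponding translates of $\cH(A)$ and $A\times B$. By \eqref{canonical}, $A_i\sim A_j$ only if $i=j$.

The group $\Gamma_i=G^{B_i}$ acts cocompactly on $B_i^\perp$, and $B_i^\perp\sim A_i$ by maximality. So $\Gamma_i$ fixes $i$, is normal in $G_i$, and acts properly and cocompactly on each slice $A_i\times\{b\}$. As $G_i$ also contains $G^{A_i}$, the $P_i$ form a cocompact family.

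Let $\pi_i\colon X\to A_i$ be the first coordinate of $p_{P_i}$. For subsets of $X$, put $d_i(S,S')=d(\pi_iS,\pi_iS')$. If $S$ and $S'$ are convex, this is the number of members of $\cH_i$ separating them. Write $i\perp j$ if every member of $\cH_i$ crosses every member of $\cH_j$. Write $i\trv j$ if $i\ne j$ and $i\not\perp j$.

\begin{proposition}\label{axioms}
There is an integer $\theta\ge2$ with the following properties.
\begin{itemize}
\item[(P0)] If $a,a',a''\in A$ and $a''\in[a,a']^\perp_a$, then $d(a,a')<\theta$ or $d(a,a'')<\theta$.
\item[(P1)] If $d_i(y,z)\ge\theta$, then fewer than $\theta$ hyperplanes separate $\{y,z\}$ from $P_i$.
\item[(P2)] If $i\trv j$, then $\diam\pi_iP_j<\theta$.
\item[(P3)] If $d_i(z,P_j)\ge\theta$, then $d_j(z,P_i)<\theta$.
\item[(P4)] If $W$ is convex, $\gamma\in\Gamma_i$ and $d(z,W)\le d(z,\gamma W)$, then $d_i(z,W)\le d_i(z,\gamma W)+2\theta$.
\end{itemize}
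\end{proposition}
\begin{proof}
For $a,a'\in A$, let $F_1=[a,a']_a^\perp$ and $Z=A\cap (F_1)_a^\perp$, so that $a,a'\in Z$. Up to $\Gamma_o$ there are finitely many pairs $(a,F_1)$. So if $d(a,a')$ is large, then $Z$ is unbounded, and $F_1\subset Z_a^\perp\sim B$ by \eqref{minimal}. By the same finiteness, we may choose $\theta$ so that whenever $d(a,a')\ge\theta$, all points of $F_1$ are at distance less than $\theta$ from $\{a\}\times B$. This gives (P0).

For (P1), take $i=o$, $a=\pi_oy$ and $a'=\pi_oz$. A hyperplane separating $\{y,z\}$ from $P_o$ crosses every member of $\cH(a,a')$, so it crosses $F_1$. It therefore separates $p_{F_1}(y)$ from $P_o$, and fewer than $\theta$ hyperplanes do so.

For (P2), note that $\diam\pi_iP_j\le\diam p_{A_i}(A_j)+\diam p_{A_i}(B_j)$. By Lemma \ref{families}(a) and \eqref{iterated}, these projections lie in finitely many $G$-orbits. After enlarging $\theta$, it is enough to show that each is bounded. If $Z=p_{A_i}(B_j)$ is unbounded, then $A_j\preceq Z^\perp\sim B_i$, so $\cH_j\subset\cH(B_i)$ by \eqref{canonical}, and $i\perp j$. If $Z=p_{A_i}(A_j)$ is unbounded, then $B_i\sim Z^\perp\sim B_j$. With $B'=p_{B_i}(B_j)$, the pair $(B'^\perp,B')$ lies above both $(A_i,B_i)$ and $(A_j,B_j)$. Hence $A_i\sim A_j$, and $i=j$.

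For (P3), let $y=p_{P_j}(z)$. A member of $\cH_j$ separating $z$ from $P_i$ separates $\{y,z\}$ from $P_i$, so (P1) applies.

For (P4), we may assume that $d_i(z,W)\ge\theta$. Let $w=p_W(z)$, so that $d_i(z,w)\ge\theta$, and put $\ell=d(z,P_i)+d(W,P_i)$. A member of $\cH(B_i)$ separates $z$ from $W$ exactly when it separates $z$ from $\gamma W$. Of the hyperplanes not crossing $P_i$, at most $\ell$ separate $z$ from $\gamma W$. At least $\ell-2\theta$ of them separate $z$ from $W$, by (P1): a hyperplane which separates $P_i$ from $z$ or from $W$ either separates $z$ from $W$, or separates $\{z,w\}$ from $P_i$. Comparing the two counts gives (P4).
\end{proof}

By (P0) and (F5), $A$ is hyperbolic. So $\Gamma_o$ acts virtually specially on $A$ by Theorem \ref{agol}.

\section{Ping-pong}\label{pingpong}
Let $N\le\Gamma_o$ be a finite index subgroup which is normal in $G_o$ and acts freely on $A$. Write $N_i\le\Gamma_i$ for its conjugates. If $i\perp j$, then $\pi_j\circ n=\pi_j$ for $n\in N_i$. In this case $N_i$ and $N_j$ normalize each other and intersect trivially, so they commute.

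Fix $\Lambda\ge10\theta$. Let $\Sigma\le G$ preserve a non-empty set $W\subset X$ and a set $J\subset I$. Call $(W,\Sigma,J)$ \emph{admissible} for $N$ if
\begin{itemize}
\item[(A1)] $d_i(P_j,W)\le\theta$ whenever $j\in J$ and $i\trv j$;
\item[(A2)] $d_j(W,nW)\ge\Lambda$ whenever $j\in J$ and $n\in N_j-\Sigma$.
\end{itemize}
In the situation of (A1), all of $\pi_iP_j$ lies within $2\theta$ of $\pi_iW$, by (P2).

Fix an admissible triple, and let $\Sigma^+=\langle\Sigma,N_j\ (j\in J)\rangle$. For $g\in\Sigma^+$, let $|g|$ be the least $m$ with $g\in N_{j_1}\cdots N_{j_m}\Sigma$, $j_s\in J$. This length is unchanged by inversion and by multiplication by $\Sigma$ on either side. Call $g$ \emph{$j$-reduced} if $|ng|\ge|g|$ for all $n\in N_j$. Put
$$\Omega=\{z\in X\mid d_j(z,nW)\ge4\theta\text{ for all }j\in J,\ n\in N_j-\Sigma\}.$$
This is a $\Sigma$-invariant set containing $W$.

\begin{lemma}\label{pp}
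Let $z\in\Omega$ and $j\in J$, and let $g$ be $j$-reduced. Then $d_j(gz,W)\le3\theta$ or $\pi_j(gz)\in\pi_j(\Sigma z)$. In either case $d_j(gz,nW)\ge4\theta$ for all $n\in N_j-\Sigma$.
\end{lemma}
\begin{proof}
The last sentence follows from the preceding one. We induct on $|g|$, the case $g\in\Sigma$ being clear. Write $g=nh$ with $n\in N_i-\Sigma$, $i\in J$ and $|h|=|g|-1$. Then $i\ne j$, and $h$ is $i$-reduced. If $i\perp j$, then $h$ is $j$-reduced because $n$ commutes with $N_j$, and $\pi_j(gz)=\pi_j(hz)$. If $i\trv j$, induction gives $d_i(gz,W)=d_i(hz,n^{-1}W)\ge4\theta$, so $d_i(gz,P_j)\ge\theta$. By (P3) we have $d_j(gz,P_i)<\theta$, and hence $d_j(gz,W)\le3\theta$.
\end{proof}

Let $g=n_1\cdots n_m\sigma$ with $m=|g|$, $n_s\in N_{j_s}$ and $\sigma\in\Sigma$. Put $g_s=n_1\cdots n_s$, $W_s=g_sW$ and $i_s=g_{s-1}j_s=g_sj_s$. Then $W_s$ is an $N_{i_s}$-translate of $W_{s-1}$, and $d_{i_s}(W_{s-1},W_s)\ge\Lambda$. By minimality of $m$, both $g_{s-1}^{-1}$ and $g_s^{-1}g$ are $j_s$-reduced. Lemma \ref{pp}, applied to the points of $W$, shows that
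\begin{equation}\label{near}
\begin{gathered}
\pi_{i_s}W_0\text{ lies within $3\theta$ of }\pi_{i_s}W_{s-1},\\
\pi_{i_s}W_m\text{ lies within $3\theta$ of }\pi_{i_s}W_s.
\end{gathered}
\end{equation}
If $g\notin\Sigma$, we call $n=n_1\in N_j-\Sigma$, where $j=j_1$, a \emph{leading letter} of $g$. It satisfies
\begin{equation}\label{leading}
|n^{-1}g|<|g|\qquad\text{and}\qquad d_j(W,gW)\ge\Lambda-3\theta.
\end{equation}

\begin{lemma}\label{bounded}
If $\diam\pi_lW\le\delta$ for all $l\notin J$, then $\diam\pi_l(\Sigma^+W)\le\delta+6\theta$ for all $l\notin\Sigma^+J$.
\end{lemma}
\begin{proof}
By equivariance it suffices to bound $\diam\pi_l(W_0\cup W_m)$. No $i_s$ equals $l$, and each $\pi_lW_s$ has diameter at most $\delta$. If $i_s\perp l$, then $\pi_lW_s=\pi_lW_{s-1}$.

Suppose that $i_s\trv l$. Since $d_{i_s}(W_0,W_m)\ge4\theta$, either $d_{i_s}(W_0,P_l)\ge\theta$ or $d_{i_s}(W_m,P_l)\ge\theta$. By (P3) and (A1), in the first case $\pi_lW_0$ lies within $3\theta$ of $\pi_lW_s$, and in the second $\pi_lW_m$ lies within $3\theta$ of $\pi_lW_{s-1}$.

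Let $s$ be the last index for which the first case occurs, or $0$ if there is none. Let $s'$ be the next index with $i_{s'}\trv l$, or $m+1$ if there is none. Then both $\pi_lW_0$ and $\pi_lW_m$ lie within $3\theta$ of $\pi_lW_s=\pi_lW_{s'-1}$.
\end{proof}

\begin{lemma}\label{cocompact}
Suppose that $W$ is convex, that $\Sigma$ acts cocompactly on $W$, and that $P_j$ meets $W$ for all $j\in J$. Then $\Sigma^+$ acts cocompactly on $\hull(\Sigma^+W)$.
\end{lemma}
\begin{proof}
Let $z$ be a point of the hull which is closest to $W$ in its $\Sigma^+$-orbit. We must bound $d(z,W)$. By (P4), $d_j(z,W)\le d_j(z,nW)+2\theta$ for all $j\in J$ and $n\in N_j$. Together with (A2), this shows that $z\in\Omega$. It also shows that $d_j(z,W)\le R$ for all $j\in J$, where $R=\diam(A/N)+3\theta$. The same holds for each point of $\Sigma z$.

If $d(z,W)>(R+\theta)\dim X$, then there are disjoint hyperplanes $V_1,\dots,V_M$ separating $W$ from $z$, in this order, with $M>R+\theta$. Call the side of $V_t$ containing $z$ its far side. Since $z$ lies in the hull, some $gW$ has a point $v$ on the far side of $V_M$. Use the notation above for $g$. Lemma \ref{pp}, applied to $g_{s-1}^{-1}$ and $z$, gives
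$$d_{i_s}(z,W_{s-1})\le R\qquad\text{and}\qquad d_{i_s}(z,W_s)\ge4\theta.$$
By \eqref{near}, $d_{i_s}(z,v)\ge\theta$. So $P_{i_s}$ meets the far side of $V_{M-\theta}$, by (P1).

We show by induction that each $W_s$ lies on the near side of $V_1$, which is absurd for $s=m$. Suppose that $W_{s-1}$ does. It meets $P_{i_s}$, so $V_1,\dots,V_{M-\theta}$ cross $P_{i_s}$. Being disjoint, they all lie in $\cH_{i_s}$ or all lie in $\cH(B_{i_s})$. The first is impossible, since they separate $z$ from $W_{s-1}$ and $M-\theta>R$. So $N_{i_s}$ preserves the sides of $V_1$, and $W_s$ also lies on the near side.
\end{proof}

\section{Filling a minimal factor}\label{filling}
We fix the constants
$$\rho=\theta\dim X,\qquad r=2(7\theta+2\rho)\dim X,\qquad D=3\theta+\rho.$$
Let $c$ be the constant which Theorem \ref{parity} assigns to $D$ and the action of $\Gamma_o\lhd G_o$ on $A$. Put
$$\Lambda=4r+c+10\theta,\qquad L=2\Lambda+4\rho+10\theta.$$

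For a convex set $C$, let $C^+$ be the hull of its $\theta$-neighborhood, which lies within $\rho$ of $C$. Let $J(C)=\{j\mid P_j\cap C^+\ne\emptyset\}$, and abbreviate $J([H])$ to $J(H)$. By (P1),
\begin{equation}\label{small}
\diam\pi_lC<\theta\quad\text{and}\quad\diam\pi_lC^+\le\theta+2\rho\qquad\text{for }l\notin J(C).
\end{equation}

Choose subgroups $N'\le N\le\Gamma_o$ as in Theorem \ref{parity}, deep enough that the following hold for all $j$.
\begin{itemize}
\item[(D1)] Each non-trivial element of $N_j$ moves each vertex of $A_j$ by at least $L$.
\item[(D2)] If $P_j$, $[H]^+$ and $[H']^+$ have a common point, and $n\in N_j$ satisfies $d_j([H']^+,n[H]^+)<\Lambda$, then $n\in G_{H'}G_H$.
\end{itemize}
Condition (D1) can be arranged by residual finiteness. In (D2) there are finitely many $G$-orbits of triples $(j,H,H')$, and it suffices to treat one triple from each, since $N$ is normal in $G_o$. Identify $A_j$ with the slice through a common point. Then $\pi_j[H]^+=A_j\cap[H]^+$, on which $\Gamma_j\cap G_H$ acts cocompactly, and likewise for $H'$. So the elements of $\Gamma_j$ satisfying the inequality form finitely many double cosets $(\Gamma_j\cap G_{H'})\gamma(\Gamma_j\cap G_H)$. By Theorem \ref{sep}, a finite index subgroup misses those which do not contain $1$.

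Let $K=\langle N_i'\mid i\in I\rangle\lhd G$ and $\bar G=G/K$. Let $Y$ be the quotient of the $1$-skeleton of $X$ by $K$. Then $\bar G$ acts properly and cocompactly on the graph $Y$. Bars denote images in $Y$ or $\bar G$. A pair of vertices $x,y\in X$ is \emph{tight} if $d(x,y)=d_Y(\bar x,\bar y)$. We allow $x=y$.

\begin{lemma}\label{tight}
If $x,y$ is tight and $n\in N_i'-\{1\}$, then
$$d_i(x,y)\le d_i(x,ny)+2\theta\qquad\text{and}\qquad d_i([x,y]^+,n[x,y]^+)\ge\Lambda.$$
\end{lemma}
\begin{proof}
The first inequality is (P4). Let $a=\pi_ix$, $a'=\pi_iy$ and $\Lambda_1=\Lambda+2\rho$. If the second fails, there are $u,u'\in[a,a']$ with $d(u,nu')\le\Lambda_1$. Then $d(a,na')\le d(a,u)+\Lambda_1+d(u',a')$, so $d(a,u')-d(a,u)\le\Lambda_1+2\theta$. Using $n^{-1}$, we get the same bound with $u$ and $u'$ exchanged. If $m$ is the median of $a,u,u'$, then each member of $\cH(m,u)$ crosses each member of $\cH(m,u')$. By (P0), $d(u,u')\le\Lambda_1+4\theta$. Hence $d(u',nu')\le2\Lambda_1+4\theta<L$, contrary to (D1).
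\end{proof}

\begin{lemma}\label{windmill}
Let $W_0=[x,y]$, where $x,y$ is tight. There is a function $\chi$ from $K$ to a well-ordered set with the following property. For each $k\ne1$ there are $i\in I$ and $n\in N_i'$ with $\chi(nk)<\chi(k)$ and $d_i(W_0,kW_0)>4r$.
\end{lemma}
\begin{proof}
We construct triples $(W_t,K_t,J_t)$ admissible for $N'$, starting with $K_0=1$. Let $J_t$ consist of all $j$ such that $d_i(P_j,W_t)\le\theta$ for every $i\trv j$. Let $K_{t+1}=K_t^+$, and let $W_{t+1}$ be the $1$-neighborhood of $K_{t+1}W_t$.

Condition (A1) holds by definition, and (A2) holds for $t=0$ by Lemma \ref{tight}. Suppose that it holds for $t$. By (P2) and (P3), $J_t$ contains every $j$ with $\diam\pi_jW_t\ge3\theta$. If $N_l'\not\le K_{t+1}$, then $l\notin K_{t+1}J_t$, so Lemma \ref{bounded} gives $\diam\pi_lW_{t+1}\le9\theta+2\le L-\Lambda$. Hence (D1) implies (A2) for $t+1$.

Each $P_j$ meets $W_t$ for large $t$, so $K=\bigcup K_t$. Put $\chi(1)=(0,0)$. For $k\in K_{t+1}-K_t$ put $\chi(k)=(t+1,|k|)$, with the length taken for the $t$-th triple. Order these pairs lexicographically and apply \eqref{leading}.
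\end{proof}

\begin{definition}
A convex set $S$ is \emph{full} if $N_i'$ preserves $S$ whenever $\diam\pi_iS>r$.
\end{definition}
Translates of full sets are full. If $S,S'$ are full, then so is $p_S(S')$, because by (F1) its projection to $A_i$ has diameter no greater than those of $S$ and $S'$. In particular, non-empty intersections of two full sets are full.

\begin{lemma}\label{lift}
\begin{enumerate}
\item[(a)] Let $x,y$ be tight and $k\in K$. If a full set $S$ meets both $[x,y]$ and $k[x,y]$, then $k$ lies in the group generated by the $N_i'$ with $\diam\pi_iS>r$. In particular, $K$-translates of $S$ are equal or disjoint.
\item[(b)] Let $S_1,\dots,S_m$ be full, where $m\le4$. Let $y_0,\dots,y_m=y_0$ be vertices of $Y$ with $y_{t-1},y_t\in\bar S_t$. Then there are lifts $x_0,\dots,x_m=x_0$ such that $x_{t-1}$ and $x_t$ lie in a common $K$-translate of $S_t$.
\item[(c)] If full sets $S,S'$ meet, then $\bar S\cap\bar S'=\overline{S\cap S'}$. Finitely many pairwise intersecting images of full sets have a common point.
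\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $k\neq1$, take $i,n$ from Lemma \ref{windmill}. Then $\diam\pi_iS>r$, so $S=nS$ meets $nk[x,y]$. Induct on $\chi(k)$.

(b) Lift the vertices and the sets in turn, so that $x_{t-1},x_t\in S_t$ and $x_m=kx_0$. If $k\ne1$, take $i,n$ from Lemma \ref{windmill} for $W_0=\{x_0\}$. Then $d_i(x_{t-1},x_t)>r$ for some $t$, so $nS_t=S_t$. Translate $x_t,\dots,x_m$ and $S_{t+1},\dots,S_m$ by $n$. This replaces $k$ by $nk$, so the process ends with $k=1$.

(c) Let $x\in S\cap S'$ and $y\in\bar S\cap\bar S'$. Lift the bigon with vertices $\bar x,y$ so that it passes through $x$. By (a) its sides are $S$ and $S'$, which proves the first assertion. For three sets, the second follows from (b) and the Helly property in $X$. For more sets, intersect each with the last, use the first assertion, and induct.
\end{proof}
Lemma \ref{windmill} also shows that each non-trivial element of $K$ moves each vertex by more than $4r$. So $K$ acts freely, and $Y$ is a simplicial graph.

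\section{Cubulating the quotient}\label{cubulate}
For a hyperplane $H$, the triple $([H]^+,G_H,J(H))$ is admissible for $N$, by (D2) with $H'=H$. Put
$$\Sigma_H=\langle G_H,\,N_j\ (j\in J(H))\rangle,\qquad\cC=\Sigma_HH,\qquad S_\cC=\hull(\Sigma_H[H]^+).$$
We call $\cC$ the \emph{class} of $H$. Since $\Sigma_{gH}=g\Sigma_Hg^{-1}$, the classes form a $G$-invariant partition of the hyperplanes. By Lemma \ref{cocompact}, $(S_\cC)$ is a cocompact family. By \eqref{small}, Lemma \ref{bounded} and (F2),
\begin{equation}\label{classfull}
\diam\pi_iS_\cC>r\quad\Longrightarrow\quad N_i\le\Sigma_H.
\end{equation}
So $S_\cC$ is full. By Lemma \ref{lift}(a), if $k\in K$ and $kS_\cC$ meets $S_\cC$, then $k\cC=\cC$.

A \emph{wall} is a set of hyperplanes of the form $U=K\cC$. Its \emph{support} is the connected set $\bar S_\cC$. Fix $x_0\in X$, and define $f_U(x)=|\cH(x_0,x)\cap U|$ mod $2$. Since $U$ is $K$-invariant, $f_U(kx)-f_U(x)$ is independent of $x$, and defines a homomorphism $K\to\mathbb Z/2$. The set $U\cap\cH_j$ is a union of $N_j$-orbits. Taking $x\in P_j$, we see from Theorem \ref{parity}(i) that the homomorphism vanishes on $N_j'$.

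Hence $f_U$ descends to $Y$, and divides $Y$ into two sides. The edges joining the two sides are the images of the edges dual to members of $U$. They lie in the support of $U$, and each edge of $Y$ belongs in this way to exactly one wall.

Let $\mathcal X$ be the CAT(0) cube complex dual to these walls \cite{Sageev, CN}. Its hyperplanes correspond to the walls, and two of them cross exactly when all four intersections of their sides in $Y$ are non-empty. There is a $\bar G$-equivariant map $\iota\colon Y\to\mathcal X$ such that $d(\iota y,\iota y')$ is the number of walls separating $y$ from $y'$.

\begin{lemma}\label{contact}
Hyperplanes $H,H'$ in contact lie in distinct walls $U,U'$. If they osculate, then no member of $U$ crosses a member of $U'$.
\end{lemma}
\begin{proof}
Let $\cC,\cC'$ be the classes of $H,H'$. The sets $S_\cC$ and $S_{\cC'}$ meet. So if $U=U'$, then $\cC=\cC'$, and $H'=gH$ with $g\in\Sigma_H-G_H$. This contradicts \eqref{leading}.

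Suppose that members of $U$ and $U'$ cross, and let $z$ lie in both their carriers. By Lemma \ref{lift}(c), we may translate by $K$ so that $z\in S_\cC\cap S_{\cC'}$. Then the two hyperplanes belong to $\cC$ and $\cC'$. We will deduce that $H$ crosses $H'$.

Choose $g'\in\Sigma_{H'}$ shortest such that $g'H'$ crosses a member of $\cC$. Then $S_\cC$ meets $[H']$ and $g'[H']$. If $g'$ has a leading letter $n\in N_j$, then $\diam\pi_jS_\cC>r$ by \eqref{leading}. So $n\cC=\cC$ by \eqref{classfull}, and $n^{-1}g'$ is a shorter choice. Thus $H'$ itself crosses a member of $\cC$.

Choose $g\in\Sigma_H$ shortest such that $gH$ crosses $H'$. Suppose that $g$ has a leading letter $n\in N_j$. As $[H']$ meets $[H]$ and $g[H]$, we get $j\in J(H')$ from \eqref{leading} and \eqref{small}, and $d_j([H'],n[H]^+)\le3\theta$ from \eqref{near}. By the Helly property and (D2), $n=h'h$ with $h'\in G_{H'}$ and $h\in G_H$. Then $h'^{-1}g=hn^{-1}g$ is a shorter choice. So $g\in G_H$, and $H$ crosses $H'$.
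\end{proof}

\begin{proposition}\label{geometric}
The group $\bar G$ acts properly and cocompactly on $\mathcal X$.
\end{proposition}
\begin{proof}
Let $x,y$ be tight. Call a class \emph{odd} if it contains an odd number of members of $\cH(x,y)$, and let $\nu$ be the number of odd classes. If $\cC$ and $k\cC$ both meet $\cH(x,y)$, where $k\in K$, then $k\cC=\cC$ by Lemma \ref{lift}(a) and \eqref{classfull}. Hence $\nu=d(\iota\bar x,\iota\bar y)$. To prove that the action is metrically proper, we bound $d(x,y)$ by a constant multiple of $\nu$. Call $j\in I$ \emph{long} if $d_j(x,y)\ge\Lambda-3\theta$.

{\bf Claim 1:} There is $R$, independent of $x$ and $y$, such that
$$d(x,y)\le\nu+R\cdot\#\{\text{long }j\}.$$

At most $\nu$ members of $\cH(x,y)$ are the only member of their class in $\cH(x,y)$. For any other $H$, there is $g\in\Sigma_H-G_H$ with $gH\in\cH(x,y)$. Let $n\in N_j-G_H$ be a leading letter of $g$. A geodesic from $x$ to $y$ meets $[H]$ and $g[H]$, so $j$ is long by \eqref{leading}. Also $d([H],P_j)\le\rho$, and $H\notin\cH(B_j)$ because $nH\ne H$.

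Fix $j$. By Lemma \ref{tight}, at most $\diam(A/N')+2\theta$ such hyperplanes $H$ lie in $\cH_j$. The others separate $P_j$ from $x$ or from $y$, and by (F2) there are at most $2(\rho+1)\dim X$ of them. This proves the claim.

{\bf Claim 2:} There are at most $\nu$ long indices.

Let $j$ be long, and put $a=\pi_jx$ and $a'=\pi_jy$. By Lemma \ref{tight}, $d(a,N_j'a')\ge\Lambda-5\theta>c$. So Theorem \ref{parity}(ii) gives an $N_j$-orbit $\omega_j\subset\cH_j$ which contains an odd number of members of $\cH(x,y)$, and has no member whose carrier in $A_j$ comes within $D$ of $a$ or $a'$. Let $\cC_j$ be the class containing $\omega_j$. We show that
\begin{equation}\label{private}
\cC_j\cap\cH(x,y)=\omega_j\cap\cH(x,y).
\end{equation}
Fix $H\in\omega_j$. A member of the left side can be written $H'=ngH$, where $n\in N_j$ and $g\in\Sigma_H$ is $j$-reduced.

Suppose that $H'\notin\cH_j$. Then $\pi_j[H']$ contains $a$ or $a'$. Indeed, otherwise there are members of $\cH_j$ separating $[H']$ from $x$ and from $y$; they lie on opposite sides of $H'$, which forces $H'$ to cross $A_j$. But by Lemma \ref{pp}, $\pi_j[H']$ lies within $3\theta+\rho=D$ of $\pi_j[nH]$. This contradicts the choice of $\omega_j$.

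So $H'\in\cH_j$, and both $[H]$ and $g[H]$ meet $P_j$. Suppose that $g$ has a leading letter in $N_i-G_H$. Then $i\ne j$, as $g$ is $j$-reduced. Also $i\not\perp j$, as otherwise $N_i$ fixes $H$. So $i\trv j$, and \eqref{leading} contradicts (P2). Hence $g\in G_H$ and $H'\in\omega_j$, which proves \eqref{private}.

Thus $\cC_j$ is odd. Suppose that $\cC_j=\cC_l$ for a long $l\ne j$. By \eqref{private} some $H\in\omega_j$ lies in $\cH_l$, so $j\trv l$. Since $l$ is long, one of $x,y$, say $y$, has $d_l(y,P_j)\ge\theta$. By (P3) and (P2), $\pi_jP_l$ lies within $2\theta$ of $a'$. But $H$ crosses $\pi_jP_l$, contrary to the choice of $\omega_j$. This proves the claim, and with it properness.

For cocompactness, suppose that two walls have disjoint supports. Each support is connected, so it lies on one side of the other wall. A path from any vertex of $Y$ reaches one of the supports before crossing either wall. So the two remaining sides are disjoint, and the walls do not cross. By Lemma \ref{lift}(c), the supports of finitely many pairwise crossing walls therefore have a common vertex. A vertex lies in boundedly many supports. So $\mathcal X$ is finite dimensional, and there are finitely many orbits of families of pairwise crossing walls. A maximal cube is determined by its hyperplanes, so the action is cocompact.
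\end{proof}

\section{The inductive step}\label{induction}
\begin{lemma}\label{intersect}
Let $Z,S\subset X$ be full and cocompact, and let $E\le\bar G$ preserve $\bar Z$ and $\bar S$. Then for some $k\in K$, a finite index subgroup of $E$ preserves the image of $p_Z(kS)$.
\end{lemma}
\begin{proof}
Choose a tight pair $x,y$ with $\bar x\in\bar Z$ and $\bar y\in\bar S$. By Lemma \ref{tight}, the triple $([x,y]^+,1,J([x,y]))$ is admissible for $N'$. The resulting group $\Sigma^+$ lies in $K$. By Lemmas \ref{bounded} and \ref{cocompact}, $C=\hull(\Sigma^+[x,y]^+)$ is full and $\bar C$ is finite.

For $e\in E$, consider the quadrilateral with vertices $\bar x,\bar y,e\bar y,e\bar x$ and sides $\bar C,\bar S,e\bar C,\bar Z$. Lift it by Lemma \ref{lift}(b), so that $x_0,x_3\in Z$ and $x_1,x_2\in kS$. Since $p_Z(x_1)\in[x_0,x_1]$ and $p_Z(x_2)\in[x_2,x_3]$, the image of $p_Z(kS)$ meets both $\bar C$ and $e\bar C$.

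Two points of $Z$ with the same image differ by an element of $K$ preserving $Z$. After changing $k$, we may therefore assume that $p_Z(kS)$ meets a fixed finite set of lifts of $\bar C\cap\bar Z$. By Lemma \ref{families}(a) and \eqref{iterated}, it is then one of finitely many sets $Z^1,\dots,Z^q$, each of them cocompact. Every $e\bar C$ meets some $\bar Z^s$, so $E$ is covered by finitely many cosets of the groups $\Stab(\bar Z^s)$. When a group is a finite union of cosets of subgroups, one of the subgroups has finite index \cite{Neumann}.
\end{proof}

\begin{proposition}\label{drop}
The action of $\bar G$ on $\mathcal X$ is Noetherian, and $\kappa(\bar G,\mathcal X)<\kappa(G,X)$.
\end{proposition}
\begin{proof}
Let $U_1,U_2,\dots$ be walls, and let $E_n\le\bar G$ be the intersection of the stabilizers of the first $n$. Put $Z_0=X$. Using Lemma \ref{intersect}, choose classes $\cC_n\subset U_n$ inductively so that a finite index subgroup of $E_n$ preserves the image of the full cocompact set $Z_n=p_{Z_{n-1}}(S_{\cC_n})$. By Lemma \ref{families}(b), $Z_n$ is eventually a fixed set $Z$. The group $E_Z$ of Lemma \ref{families}(c) preserves every $\cC_n$. Its image lies in every $E_n$ and has finite index in $\Stab(\bar Z)$. So it has finite index in $E_n$ for large $n$, and the sequence $E_n$ is eventually constant. Thus the new action satisfies (4), and is Noetherian.

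For convex $S\subset X$, put $\Phi S=\hull(\iota\bar S)\subset\mathcal X$. By (F2), $\Phi$ preserves $\preceq$. A wall crossing $\Phi S$ contains a member of $\cH(S)$. Crossing hyperplanes of $X$ lie in distinct walls, by Lemma \ref{contact}, and the four corners of a square show that these walls cross. So $\Phi$ takes a product pair to a product pair, provided that both images are unbounded.

Let $(Q,Q')$ be a maximal product pair in $\mathcal X$. Apply the first paragraph to an enumeration of $\cH(Q')$. The group $\bar G^{Q'}$ lies in every $E_n$, and acts cocompactly on $Q'^\perp\succeq Q$ by Lemma \ref{perps}. Hence $Q\preceq\Phi Z$.

Fix $x\in Z$. Since $\cH(Z)\subset\cH(S_{\cC_n})$, each $S_{\cC_n}$ contains a slice $Z\times\{y\}$, and so meets $Z'=Z_x^\perp$. Every point of $S_{\cC_n}$ is uniformly close to an edge dual to a member of $\cC_n$. So every $U_n$ crosses the hull of a fixed neighborhood of $\Phi Z'$, and $Q'\preceq\Phi Z'$.

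In particular $(Z,Z')$ is a product pair. If $(F,F')$ is a maximal pair above it, then $(Q,Q')\sim(\Phi F,\Phi F')$ by maximality. So every orbit counted by $\kappa(\bar G,\mathcal X)$ is the image of one counted by $\kappa(G,X)$. The orbit of $(A,B)$ contributes nothing, since $\bar A$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{equiv}, it remains to show that a Noetherian action is virtually special. We induct on $\kappa(G,X)$. If it is zero, then $G$ is hyperbolic and Theorem \ref{agol} applies. Otherwise, by Propositions \ref{geometric} and \ref{drop} and induction, some finite index normal subgroup $\bar G_0\lhd\bar G$ acts specially on $\mathcal X$.

Let $H,H'$ be osculating hyperplanes of $X$, lying in walls $U,U'$. Consider the set of $\bar g\in\bar G$ such that a member of $\bar gU'$ crosses a member of $U$. There are finitely many $G$-orbits of crossing pairs in $X$, so this set is a finite union of double cosets $\Stab(U)\bar g\Stab(U')$. By Lemma \ref{contact} it does not contain $1$. By Theorem \ref{sep}, we may shrink $\bar G_0$, keeping it normal and of finite index, so that it misses this set. Do this for one pair from each of the finitely many orbits of osculating pairs.

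Let $G_0$ be the preimage of $\bar G_0$ in $G$. If $H,H'$ osculate, then by construction no $G_0$-translate of $H'$ crosses $H$. The group $G_0$ acts freely on vertices, because $\bar G_0$ and $K$ do. Hyperplanes in contact in $X$ determine distinct hyperplanes in contact in $\mathcal X$, so they lie in different $G_0$-orbits. Finally, no member of the wall $U$ containing $H$ crosses $H$, so $f_U$ is constant on each side of $[H]$. An element exchanging the sides of $H$ therefore exchanges those of $U$, and cannot lie in $G_0$. So $G_0$ acts specially on $X$.
\end{proof}

\section{Conclusion}
In a graph of non-positively curved cube complexes, the edge spaces are attached to the vertex spaces by local isometries.

\begin{theorem}\label{graphs}
A compact graph of non-positively curved cube complexes with virtually special vertex spaces is virtually special if and only if its fundamental group has finite stature with respect to the vertex groups. This holds in particular if the edge groups form a malnormal collection.
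\end{theorem}
\begin{proof}
Let $G$ be the fundamental group, $X$ the universal cover, and $T$ the Bass--Serre tree. The vertex spaces $X_v$, $v\in T$, form a cocompact family, so necessity follows from Lemma \ref{families}(d). In the malnormal case no non-trivial element fixes two edges of $T$, so finite stature holds.

Assume finite stature. By (F3) and Lemma \ref{cohopf}, strict chains of pointwise stabilizers of finite subsets of $T$ have bounded length. Each $G_v$ acts on $X_v$ in a Noetherian way, so Lemma \ref{families} is available inside $X_v$.

{\bf Claim:} The sets $p_{X_v}(X_w)$, $w\in T$, lie in finitely many $G_v$-orbits.

Let $w=w_0,\dots,w_m=v$ be a geodesic. Put $Z_s=p_{X_{w_s}}(X_w)$ and $E_s=G_w\cap G_{w_s}$, and let $b_s$ be the number of vertices of the finite complex $Z_s/E_s$. This complex maps to $X/G$ by a local isometry, so a bound on $b_s$ leaves finitely many $G$-orbits of pairs $(Z_s,E_s)$. Let $e$ be the edge from $w_{s-1}$ to $w_s$, and let $X_e\subset X_{w_{s-1}}$ be the attached copy of its edge space. Then $E_s=E_{s-1}\cap G_e$, and $Z_s$ is $E_s$-equivariantly isomorphic to $p_{Z_{s-1}}(X_e)$. If $E_s=E_{s-1}$, then $b_s\le b_{s-1}$. In any case, parts (a) and (c) of Lemma \ref{families}, applied to the edge spaces in $X_{w_{s-1}}$, bound $b_s$ in terms of $b_{s-1}$. Since $E_s$ changes boundedly many times, $b_m$ is bounded. This proves the claim.

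Let $C_n$ be an increasing sequence of finite convex sets containing a point $x\in X_v$. By Theorem \ref{main} and Proposition \ref{equiv}, it suffices to show that $G^{C_n}$ is eventually constant.

Suppose first that some $C_n$ leaves $X_v$. Let $T_n$ be the set of $w$ such that $C_n$ meets $X_w$. Eventually $\Fix(T_n)$ is a fixed group $E=\langle e_1,\dots,e_p\rangle$, and $G^{C_n}$ consists of the elements of $E$ preserving the sides of the hyperplanes which cross the sets $C_n\cap X_w$. For $w\in\bigcup T_n$, each $e_s$ moves $p_{X_w}(x)$ by at most $d(x,e_sx)$. So the tuples $(w,e_1,\dots,e_p)$ fall into finitely many $G$-orbits, with $G$ acting on the $e_s$ by conjugation. That is, there are $u_1,\dots,u_q\in\bigcup T_n$ such that each such $w$ equals $h_wu_s$ for some $s$ and some $h_w$ centralizing $E$. An element of $E$ preserves a halfspace if and only if it preserves its image under $h_w^{-1}$. So $G^{C_n}$ is the intersection of $E$ with $q$ groups, the $s$-th of which is an intersection, decreasing with $n$, of stabilizers in $G_{u_s}$ of halfspaces of $X_{u_s}$. Each is eventually constant by Lemma \ref{families}(d).

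Suppose now that every $C_n$ lies in $X_v$. Let $T_n$ instead be the set of $w$ with $\cH(C_n)\subset\cH(X_w)$. By the claim and Lemma \ref{families}(a), $T_n$ is eventually a fixed set $T_\infty$. Start from $X_v$ and successively project the $X_w$, $w\in T_\infty$, onto the current set. By the claim and Lemma \ref{families}(b), we reach a convex set $Z\subset X_v$ with $\cH(Z)=\bigcap_{w\in T_\infty}\cH(X_w)$. The group $E=\Fix(T_\infty)$ is the pointwise stabilizer of a finite subset, so it acts cocompactly on $Z$.

The setwise stabilizer $Q$ of $T_\infty$ contains $G^{C_n}$ for large $n$. It preserves $\cH(Z)$, so it acts on the first factor of $Z\times Z^\perp$. It normalizes $E$, so it acts on the finite complex $Z/E$. Hence $Q'=E\cdot(Q\cap G^Z)$ has finite index in $Q$. Since $\cH(C_n)\subset\cH(Z)$, we have $Q'\cap G^{C_n}=(E\cap G^{C_n})\cdot(Q\cap G^Z)$. This is eventually constant, because $E\le G_v$. So $G^{C_n}$ is eventually constant too.
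\end{proof}

Our last result is an analogue of the theorem of \cite{GM22, OR} in which the peripheral subcomplexes may overlap in unbounded sets. When the family is empty it is Theorem \ref{agol}.

\begin{cor}
Let $(S_t)$ be a cocompact family such that each $G_t$ acts virtually specially on $S_t$. Suppose that for some $R$, every product $C\times C^\perp_x$ whose factors have diameter at least $R$ lies in some $S_t$. Then $G$ acts virtually specially on $X$.
\end{cor}
\begin{proof}
Let $C_n\ni x$ be increasing finite convex sets. We may assume that their union is unbounded and that every $G^{C_n}$ is infinite, so that $(C_n)_x^\perp$ is unbounded. After passing to a subsequence, a single $S_t$ contains every $C_n\times(C_n)_x^\perp$. The group $G^{C_n}$ preserves this product, so the $G^{C_n}$-orbit of $t$ is finite. Thus the eventually constant group $G_t\cap G^{C_n}$ has finite index in $G^{C_n}$. The action is therefore Noetherian, and Theorem \ref{main} applies.
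\end{proof}

\appendix
\section{Detecting distance by parity}
This appendix proves the result used to choose $N$ and $N'$. It does not depend on Sections \ref{chain}--\ref{induction}. Given a group $N$ acting on a CAT(0) cube complex, call an $N$-orbit of hyperplanes \emph{odd} for $(a,a')$ if it contains an odd number of members of $\cH(a,a')$. Distances to hyperplanes are measured to their carriers.

\begin{theorem}\label{parity}
Let a group $\Delta$ act on a CAT(0) cube complex $A$, and let $\Gamma\lhd\Delta$ act properly, cocompactly and virtually specially. For each $D$ there is $c$ such that every finite index subgroup of $\Gamma$ contains finite index subgroups $N'\le N$, normal in $\Delta$ and acting freely on $A$, with the following properties.
\begin{enumerate}
\item[(i)] If $a'\in N'a$, then no $N$-orbit is odd for $(a,a')$.
\item[(ii)] If $d(a,N'a')>c$, then some $N$-orbit which is odd for $(a,a')$ has no member within $D$ of $a$ or $a'$.
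\end{enumerate}
\end{theorem}
\begin{proof}
Choose an integer $c$ so that at most $c/2$ hyperplanes come within $D$ of any vertex. Inside the given subgroup, choose a finite index subgroup $N_0$ which is characteristic in $\Gamma$ and acts specially. By Theorem \ref{sep}, we may also arrange that distinct hyperplanes in one $N_0$-orbit are more than $2(D+c)$ apart. Call the $N_0$-orbit of a hyperplane its \emph{label}, and give each edge the label of its hyperplane.

Let $\mathsf W$ be the right-angled Coxeter group generated by the labels, in which two labels commute if they have crossing representatives. An edge path from $a$ to $a'$ spells an element $w(a,a')\in\mathsf W$, which does not depend on the path. The map $n\mapsto w(a,na)$ is a homomorphism $N_0\to\mathsf W$, and changing $a$ conjugates it. Let $N_1$ be the preimage of $[\mathsf W,\mathsf W]$.

The group $\mathsf W$ acts on the vertices of $A$ on the right. A label $s$ moves a vertex across the incident edge labeled $s$ if there is one, and fixes it otherwise. This is the canonical completion of \cite{HW08}, in the form given in \cite{Shep}. It is an action because a vertex has at most one edge with each label, and adjacent edges with commuting labels span a square. It commutes with $N_0$, and $a\cdot w(a,a')=a'$.

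Choose a fully invariant finite index subgroup $M$ of $\mathsf W$ which lies in $[\mathsf W,\mathsf W]$ and acts trivially on the finite set $A/N_1$. Define
$$N=\{n\in N_0\mid w(a,na)\in M\}.$$
Let $N'$ consist of the $n\in N$ such that no $N$-orbit is odd for $(a,na)$. This is the kernel of a homomorphism from $N$ to a finite elementary abelian $2$-group. Neither group depends on $a$, and (i) holds. Both are normal in $\Delta$, since $\Delta$ permutes the labels and so acts on $\mathsf W$ preserving $M$.

Let $Q=\mathsf W/M$. Since $M$ is fully invariant, killing a label $s$ defines a retraction $\tau_s$ from $Q$ onto the subgroup $Q_s$ generated by the other labels. Given a vertex $b$, put $\varphi_s(y)=w(b,y)Q_s\in Q/Q_s$. This function is $N$-invariant and changes only across edges labeled $s$. If $H$ has label $s$, then $\varphi_s$ is constant on each side of $[H]$. The sum of the two values, in the $\mathbb Z/2$-vector space with basis $Q/Q_s$, depends only on the orbit $\omega=NH$; call it $\partial\omega$. Summing along a geodesic gives
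\begin{equation}\label{boundary}
\varphi_s(b)+\varphi_s(y)=\sum\{\partial\omega\mid\omega\text{ has label $s$ and is odd for }(b,y)\}.
\end{equation}

To prove (ii), suppose that every orbit odd for $(a,a')$ has a member within $D$ of $a$ or $a'$. We show that $d(a,N'a')\le c$.

Let $T$ be the set of labels of the odd orbits, so that $|T|\le c$. For $s\notin T$, equation \eqref{boundary} with $b=a$ shows that $\tau_s$ fixes the image of $w(a,a')$ in $Q$. Applying all these $\tau_s$, we see that $w(a,a')$ agrees modulo $M$ with a word $u$ in $T$. Put $b=a\cdot u$. Then $a'=nb$ for some $n\in N_1$. All members of $\cH(a,b)$ have labels in $T$, whereas $c+1$ consecutive edges of a geodesic have distinct labels. Hence $d(a,b)\le c$, and it remains to show that $n\in N'$.

Every orbit odd for $(b,nb)$ is odd for $(a,b)$ or for $(a,a')$, so it has a member within $D+c$ of $b$ or $nb$. For each label $s$, at most one hyperplane $H_s$ with that label comes within $D+c$ of $b$. So the odd orbits with label $s$ are among $NH_s$ and $NnH_s$, and there are none if $H_s$ does not exist.

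Let $q\in Q$ be the image of $w(b,nb)$, and base $\varphi_s$ at $b$, so that $\varphi_s(ny)=q\varphi_s(y)$. We claim that $q$ fixes a point of $Q/Q_s$. Put $\alpha=\varphi_s(b)$. If $H_s$ does not exist, then $q\alpha=\alpha$ by \eqref{boundary}. Otherwise $\varphi_s$ takes the value $\alpha$ on the side of $[H_s]$ facing $b$, and some value $\beta$ on the other side. Then \eqref{boundary} reads
$$\alpha+q\alpha=\epsilon(\alpha+\beta)+\epsilon'(q\alpha+q\beta),\qquad\epsilon,\epsilon'\in\{0,1\}.$$
The parity of the number of letters $s$ is well defined on $Q/Q_s$. Since $n\in N_1$, it is even on $\alpha,q\alpha$ and odd on $\beta,q\beta$. Hence $\epsilon\beta+\epsilon'q\beta=0$. So either $q\beta=\beta$, or $\epsilon=\epsilon'=0$ and $q\alpha=\alpha$. This proves the claim.

Thus $q$ is conjugate into $Q_s$, and so $\tau_s(q)$ is conjugate to $q$, for every $s$. Applying all the $\tau_s$ in turn, we find that $q$ is conjugate to $1$. Hence $n\in N$, and $NH_s=NnH_s$. So for each $s$ at most one orbit with label $s$ is odd for $(b,nb)$. The number of such orbits is even, since $n\in N_1$. So there are none, and $n\in N'$.
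\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AGM} I.~Agol, D.~Groves and J.~F. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. \textbf{13} (2009), 1043--1073.

\bibitem{BHS} J.~Behrstock, M.~F. Hagen and A.~Sisto, \emph{Hierarchically hyperbolic spaces, I: Curve complexes for cubical groups}, Geom. Topol. \textbf{21} (2017).

\bibitem{BM} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000), 151--194.

\bibitem{CN} I.~Chatterji and G.~Niblo, \emph{From wall spaces to CAT(0) cube complexes}, Internat. J. Algebra Comput. \textbf{15} (2005).

\bibitem{Dah} F.~Dahmani, \emph{The normal closure of big Dehn twists and plate spinning with rotating families}, Geom. Topol. \textbf{22} (2018).

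\bibitem{DGO} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).

\bibitem{DHS} F.~Dahmani, M.~F. Hagen and A.~Sisto, \emph{Dehn filling Dehn twists}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{151} (2021).

\bibitem{Gitik} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra \textbf{217} (1999).

\bibitem{GM22} D.~Groves and J.~F. Manning, \emph{Specializing cubulated relatively hyperbolic groups}, J. Topol. \textbf{15} (2022), arXiv:2008.13677.

\bibitem{GM23} D.~Groves and J.~F. Manning, \emph{Hyperbolic groups acting improperly}, Geom. Topol. \textbf{27} (2023).

\bibitem{Hagen} M.~F. Hagen, \emph{Weak hyperbolicity of cube complexes and quasi-arboreal groups}, J. Topol. \textbf{7} (2014).

\bibitem{HS} M.~F. Hagen and T.~Susse, \emph{On hierarchical hyperbolicity of cubical groups}, Israel J. Math. \textbf{236} (2020).

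\bibitem{HW08} F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem{HW12} F.~Haglund and D.~T. Wise, \emph{A combination theorem for special cube complexes}, Ann. of Math. (2) \textbf{176} (2012).

\bibitem{HuW} J.~Huang and D.~T. Wise, \emph{Virtual specialness of certain graphs of special cube complexes}, Math. Ann. (2024), arXiv:1904.06799.

\bibitem{Li1} C.~Li, \emph{Finite stature in graphs of cube complexes with cyclonormal edges}, preprint, 2026, arXiv:2601.01057.

\bibitem{Li2} C.~Li, \emph{Virtual specialness of the double}, preprint, 2026, arXiv:2605.21734.

\bibitem{MP} E.~Mart\'{\i}nez-Pedroza, \emph{Combination of quasiconvex subgroups of relatively hyperbolic groups}, Groups Geom. Dyn. \textbf{3} (2009).

\bibitem{Neumann} B.~H. Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954).

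\bibitem{OR} E.~Oreg\'on-Reyes, \emph{On cubulated relatively hyperbolic groups}, Geom. Topol. \textbf{27} (2023), arXiv:2003.12702.

\bibitem{Sageev} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. (3) \textbf{71} (1995), 585--617.

\bibitem{Shep} S.~Shepherd, \emph{Imitator homomorphisms for special cube complexes}, Trans. Amer. Math. Soc. \textbf{376} (2023), arXiv:2107.10925.

\bibitem{Wise} D.~T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud., vol. 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
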